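\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newenvironment{proof1}{\noindent\textbf{Proof} }{\hfill$\square$\medskip}
\newcommand{\ep}{\varepsilon}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\so}{\mathfrak{so}(d)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\spn}{\mathrm{span}\,}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\sect}[1]{\stepcounter{section}\bigskip\bigskip\noindent{\bf \thesection. #1}\par\nopagebreak\bigskip}

\begin{document}

\centerline{\bf NON-COLLAPSING AND UNIFORM ALGEBRAIC APPROXIMATION}
\centerline{\bf OF K\"AHLER-EINSTEIN METRICS WITH NEGATIVE SCALAR CURVATURE}

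\bigskip\bigskip
\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract.} \ We prove that a compact K\"ahler-Einstein manifold with $\Ric(\omega)=-\omega$ has bounded geometry outside a set of small relative volume, with bounds independent of its volume and topology. As a consequence, the pluricanonical Bergman metrics converge in mean to the K\"ahler-Einstein metric uniformly over all canonically polarized manifolds of a given dimension. The non-collapsing holds for all closed Einstein manifolds with negative Einstein constant and bounded mean square curvature. This extends a theorem of Cheeger and Tian from dimension four to every dimension.

\sect{Introduction}

Let $X$ be a compact complex manifold of dimension $n$ with ample canonical bundle. By the theorem of Aubin \cite{A} and Yau \cite{Y1}, the class $c_1(K_X)$ contains exactly one K\"ahler form with $\Ric(\omega)=-\omega$. Yau asked whether such metrics can be recovered from projective embeddings \cite{Y2}. Tian \cite{Ti} proved that the Bergman metrics converge, and Donaldson \cite{D} did the same for balanced metrics. Song and Weinkove \cite{SW} used peak sections to show that Tsuji's iteration \cite{Ts} converges uniformly on $X$; see \cite{B}, \cite{DT} for later developments.

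In all of these results $X$ is fixed. The degree needed for a given accuracy depends on the curvature and injectivity radius of $\omega$, which are not known in advance and which degenerate in families. The estimates of Donaldson and Sun \cite{DS} are uniform in $X$, but they assume non-collapsing, and this assumption already fails for curves. In this paper we show that one degree, depending only on the dimension and the accuracy, works for every $X$.

To state this, let $h$ be the Hermitian metric on $K_X$ determined by $\omega^n$. Let $\sigma_0,\dots,\sigma_N$ be an orthonormal basis of $H^0(X,K_X^m)$ for $h^m$ and $\omega^n/n!$, and put
$$B_m=\sum_i|\sigma_i|^2_{h^m},\qquad \omega_m=\omega+\frac{\sqrt{-1}}{2\pi m}\,\partial\overline\partial\log B_m .$$
Thus $m\omega_m$ is the pull-back of the Fubini-Study form by the $m$-canonical map.

\bigskip\noindent
{\bf Theorem 1} \emph{For every $n$ and $\ep>0$ there is an integer $m_0=m_0(n,\ep)$ such that, for every compact complex $n$-fold $X$ with ample canonical bundle and every $m\ge m_0$,
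$$\int_X\Big(|\omega_m-\omega|_\omega+|m^{-n}B_m-1|\Big)\,\omega^n\le\ep\int_X\omega^n .$$}

Behind this lies a thick-thin decomposition. We scale the Riemannian metric so that $\Ric=-g$. The \emph{regularity radius} $r(x)$ is the largest $r\le1$ such that the injectivity radius at $x$ is at least $r$ and $|\Rm|\le r^{-2}$ on $B(x,r)$. The next statement is our main result.

\bigskip\noindent
{\bf Theorem 2} \emph{For every $n$ and $\ep>0$ there is $r=r(n,\ep)>0$ such that every compact K\"ahler-Einstein manifold $X$ of complex dimension $n$ with $\Ric=-g$ satisfies
$$\vol\{x\in X : r(x)<r\}\le\ep\,\vol(X).$$
The same holds, with $r=r(d,\Lambda,\ep)$, for every closed Riemannian $d$-manifold $M$ with $\Ric=-g$ and $\int_M|\Rm|^2\le\Lambda\,\vol(M)$.}

\bigskip
In particular $X$ contains at least $c(n)K_X^n$ disjoint balls of a definite radius and bounded geometry. To see this, take $\ep=1/2$ and a maximal $r$-separated subset of $\{r(x)\ge r\}$, and apply Bishop's inequality. Hence every sequence of such manifolds has a non-collapsed pointed limit.

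Several cases were known. For ball quotients, the existence of a ball of definite size is the Kazhdan-Margulis theorem \cite{KM}, and a version in measure is due to Gelander \cite{Ge}. Cheeger and Tian \cite{CT} proved non-collapsing for Einstein four-manifolds. Their argument uses the Gauss-Bonnet formula and the scale invariance of $\int|\Rm|^2$, both special to that dimension. In higher dimensions, Song \cite{S} and Song, Sturm and Wang \cite{SSW} proved compactness without loss of volume when $K_X^n$ is bounded. They rely on the compactness of the moduli space of stable varieties, and so on the minimal model program. Collapse with bounded sectional curvature was studied by Rong \cite{R} and by Naber and Tian \cite{NT}. Without a bound on the volume or the curvature, even the existence of one ball of definite volume was, to our knowledge, open for $n\ge3$.

The essential step needs neither a complex structure nor a lower Ricci bound.

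\bigskip\noindent
{\bf Theorem 3} \emph{For every $d\ge2$ and $\Lambda,\ep>0$ there is $v>0$ with the following property. If $(M,g)$ is a closed Riemannian $d$-manifold with
\begin{equation}\label{hyp}
\Ric\le-g,\qquad \int_M\big(|\Rm|^2+|\nabla\Rm|\big)\le\Lambda\,\vol(M),
\end{equation}
then $\vol\{x\in M:\vol\,B(x,1)<v\}\le\ep\,\vol(M)$.}

\bigskip\noindent
Three remarks are in order.
\begin{enumerate}
\item The exceptional set in Theorem 2 cannot be removed, as one sees by pinching a geodesic on a hyperbolic surface. Flat tori show that the sign of the Ricci curvature matters. Our constants come from a compactness argument and are not effective.
\item With only integral bounds on the curvature we have no local covering spaces of a definite size, so we cannot use the structure theory of collapse. Instead we measure how well a short path in the frame bundle is determined by its endpoint. At a typical point, the first scale at which it is not determined yields a lattice of commuting infinitesimal isometries. A Bochner formula then rules this lattice out.
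\item Several ingredients adapt older ideas. The commutativity of the shortest loops goes back to Zassenhaus, Margulis and Gromov \cite{Gr}. The transport equation is Kostant's equation for Killing fields \cite{Ko}, and the way we control its error is modelled on DiPerna and Lions \cite{DL}. Lemma \ref{bochner} is a measure-theoretic relative of Rong's Bochner theorem \cite{R}. Random base points are used as in \cite{BS}.
\end{enumerate}

In section 2 we count short paths in the frame bundle, and in section 3 we attach closed subgroups to the limits of these counts. Theorem 3 is proved in section 4, and Theorems 2 and 1 in section 5.

\sect{Short paths in the frame bundle}

Let $(M,g)$ be a closed Riemannian manifold of dimension $d\ge2$. In sections 2 and 3, constants depend on $d$ and on the test functions in use, but never on $M$.

Let $P$ be the orthonormal frame bundle. Put $\g=\R^d\oplus\so$ and $D=\dim\g$, with the Hilbert-Schmidt norm on $\so$. Each $\xi=(v,A)\in\g$ defines a vector field $E_\xi$ on $P$, the sum of the standard horizontal field of $v$ and the fundamental field of $A$. We give $P$ the metric for which $\xi\mapsto E_\xi(p)$ is an isometry at each $p$. Then $P\to M$ is a Riemannian submersion, and the volume of its fibers depends only on $d$.

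Write $R(p)$ for the curvature tensor expressed in the frame $p$. The structure equations say that $[E_\xi,E_\eta](p)=E_{L\xi}(p)$ with $L=L^{R(p)}_\eta$, where
\begin{equation}\label{L}
L^R_{(v',A')}(v,A)=\big(Av'-A'v,\ [A,A']-R(v,v')\big).
\end{equation}
Each $L^R_\eta$ is traceless, so the flows of the $E_\eta$ preserve volume. We write $p\cdot\xi$ for the image of $p$ under the time-one flow of $E_\xi$.

Set $\kappa=(1+|\Rm|^2)^{1/2}$ and $F=\kappa^2+|\nabla\Rm|$, viewed as functions on $P$. Then $|L^{R(p)}_\eta|\le C|\eta|\kappa$ and $|E_\eta R|+|E_\eta\kappa|\le C|\eta|F$. For a function $f$ on $P$ let $\bar f(p,\xi)=\int_0^1f(p\cdot t\xi)\,dt$, and define
$$a(p,\xi)=|\xi|\,\bar\kappa(p,\xi).$$
Since $\bar\kappa\le\bar\kappa^2\le\bar F$, we have $a\le|\xi|\bar F$ and $a^2\le|\xi|^2\bar F$. Given $a_0>0$, let $\chi=\chi_0(a)$, where $\chi_0$ is a smooth cut-off with values in $[0,1]$, equal to $1$ on $[0,a_0/2]$ and to $0$ on $[a_0,\infty)$. Then $\chi$ is smooth and has compact support in $P\times\g$.

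\begin{lemma}\label{jacobi}
There is $a_0=a_0(d)>0$ such that the following holds on $\{a<2a_0\}$. The map $(p,\xi)\mapsto(p,q)=(p,p\cdot\xi)$ is a local diffeomorphism. The Jacobian $j$ of $\xi\mapsto p\cdot\xi$ satisfies $j=1+O(a)$ and $\frac12\le j\le2$. If $p$ and $q$ move with velocities $E_\eta$ and $E_{\eta'}$, where $|\eta|,|\eta'|\le1$, then
$$\dot\xi=\eta'-\eta+O(a),\qquad \dot\chi=O(|\xi|\bar F).$$
If $\eta'=\eta$, then moreover $\dot\xi=L^{R(p)}_\eta\xi+O(|\xi|^2\bar F)$.
\end{lemma}
\begin{proof1}
Write the variation field of the curve $t\mapsto p\cdot t\xi$ as $E_{J(t)}$. It commutes with the velocity field, and so
$$J'(t)=\dot\xi-L^{R(p\cdot t\xi)}_{J(t)}\,\xi .$$
The integral over $[0,1]$ of the norm of the last term is at most $Ca\sup|J|$. For small $a_0$ it follows that $\sup|J|\le C(|J(0)|+|\dot\xi|)$ and $J(t)=J(0)+t\dot\xi+O(a\sup|J|)$. This gives the local invertibility, the estimate for $j$, and the first formula for $\dot\xi$.

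Next, $|\dot a|\le|\dot\xi|\bar\kappa+C|\xi|\bar F$. Where $\chi_0'(a)\ne0$ we have $a\ge a_0/2$, and hence $\bar\kappa\le C|\xi|\bar\kappa^2\le C|\xi|\bar F$. This bounds $\dot\chi$.

Finally, if $J(0)=J(1)=\eta$ then $J=\eta+O(a)$ and $\dot\xi=\int_0^1L^{R(p\cdot t\xi)}_{J(t)}\xi\,dt$. Replacing $J$ by $\eta$ changes the integral by $O(a^2)$. Replacing $R(p\cdot t\xi)$ by $R(p)$ then changes it by $O(|\xi|^2\bar F)$.
\end{proof1}

We now fix a scale $0<\rho\le1$ and write $\xi=\rho\zeta$. Let $\jp\zeta=(1+|\zeta|^2)^{1/2}$, and let $w$ be the multiple of $\jp\zeta^{-D-2}$ with $\int_\g w=1$. Let $\cT$ be the space of smooth functions $\varphi$ on $\g$ with $|\partial^\alpha\varphi|\le C_\alpha\jp\zeta^{-|\alpha|}w$ for all $\alpha$. It contains $w$, and it is preserved by $\varphi\mapsto\varphi^L:=d\varphi_\zeta(L\zeta)$ for every $L\in\mathrm{End}(\g)$.

We count the paths from $p$ to $q$ with a weight:
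$$u[\varphi](p,q)=\sum_{\zeta:\ p\cdot\rho\zeta=q}\varphi(\zeta)\,\chi(p,\rho\zeta).$$
By Lemma \ref{jacobi} the sum is finite, and $u[\varphi]$ is smooth when $\varphi$ is. For bounded $f$ on $P$, the area formula gives
\begin{equation}\label{area}
\rho^{-D}\int_Pf(q)\,u[\varphi](p,q)\,dq=\int_\g f(p\cdot\rho\zeta)\,\varphi\,\chi\,j\,d\zeta .
\end{equation}
Errors will be measured by
$$\cE_\rho(p)=\rho\int_\g\jp\zeta\,w(\zeta)\,\bar F(p,\rho\zeta)\,d\zeta,\qquad
\cE'_\rho(p)=\int_\g w(\zeta)\,\overline{\cE_\rho}(p,\rho\zeta)\,d\zeta .$$
A change of variables shows that $\cE_{\lambda\rho}\le C_\lambda\cE_\rho$ for $\lambda>0$. Because the flows preserve volume,
\begin{equation}\label{mean}
\int_P(\cE_\rho+\cE'_\rho)\le C\rho\int_PF .
\end{equation}
The factor $\rho$ will allow us to sum the errors over all small dyadic scales.

Let $u_*(p,q)$ be the sum of $\rho\jp\zeta w(\zeta)\bar F(p,\rho\zeta)$ over those $\zeta$ with $p\cdot\rho\zeta=q$ and $a(p,\rho\zeta)\le a_0$. Then $\rho^{-D}\int_Pu_*\,dq\le2\cE_\rho(p)$. Differentiate $u[\varphi]$ term by term and apply Lemma \ref{jacobi}. For $\varphi\in\cT$ and $|\eta|\le1$ this gives
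\begin{align}
\rho\,E^q_\eta\,u[\varphi]&=u[\partial_\eta\varphi]+O(u_*),\label{transl}\\
(E^p_\eta+E^q_\eta)\,u[\varphi]&=u[\varphi^L]+O(u_*),\qquad L=L^{R(p)}_\eta .\label{transp}
\end{align}
The superscripts indicate the variable being differentiated. The constants depend only on $d$ and $\sup\,(|\varphi|+\jp\zeta|\nabla\varphi|)/w$.

The number of paths from $p$ to $q$ may be enormous, so we only use homogeneous expressions in the $u[\varphi]$. An \emph{observable} $S$ consists of functions $\varphi_0,\dots,\varphi_s\in\cT$ with $\inf\varphi_0/w>0$, together with a smooth function $G$ on $\R^s$. We put $\hat G(t_0,\dots,t_s)=t_0\,G(t_1/t_0,\dots,t_s/t_0)$, $\hat G(0)=0$, and
$$S_\rho(p)=\rho^{-D}\int_P\hat G\big(u[\varphi_0],\dots,u[\varphi_s]\big)(p,q)\,dq .$$
The argument of $\hat G$ stays in a cone $\{|t_k|\le Ct_0\}$, on which $\nabla\hat G$ is bounded. So $S_\rho$ is bounded independently of $M$ and $\rho$.

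For $\gamma\in\mathrm{GL}(\g)$, let $S^\gamma$ be the observable obtained by replacing each $\varphi_k$ with $|\det\gamma|\,\varphi_k\circ\gamma$. Then $(S^\gamma)^{\gamma'}=S^{\gamma\gamma'}$, and $S_{\rho/\lambda}=(S^\lambda)_\rho$ for scalars $\lambda>0$. The derivative $\partial_LS=\frac d{dt}\big|_{t=0}S^{\exp tL}$ is again an observable, and it is linear in $L$.

\begin{lemma}\label{deriv}
The function $S_\rho$ is $C^1$ on $P$, and
$$E_\eta S_\rho(p)=(\partial_LS)_\rho(p)+O\big(|\eta|\,\cE_\rho(p)\big),\qquad L=L^{R(p)}_\eta .$$
\end{lemma}
\begin{proof1}
At a zero of $u[\varphi_0]$, the non-negative functions $Cu[\varphi_0]\pm u[\varphi_k]$ attain their minimum. So all the $u[\varphi_k]$ vanish there together with their first derivatives, and the integrand defining $S_\rho$ is $C^1$. The flow of $E_\eta$ preserves $dq$, so we may compute $E_\eta S_\rho$ by applying $E^p_\eta+E^q_\eta$ to the integrand. Now use (\ref{transp}), the bound on $\nabla\hat G$, and $\mathrm{tr}\,L=0$.
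\end{proof1}

\sect{Limit groups}

Fix $p$ and $\rho$, and write $q(\zeta)=p\cdot\rho\zeta$ and $d\mu=\chi jw\,d\zeta$. Since $|\chi j-1|\le Ca\le C\rho\jp\zeta\bar F$, the total variation of $\mu-w\,d\zeta$ is at most $C\cE_\rho(p)$. For bounded measurable $f$ on $\g$ define
$$Tf=\frac{u[fw]}{u[w]}\big(p,q(\zeta)\big)\quad\textrm{on }\{\chi>0\},$$
and $Tf=0$ elsewhere. By (\ref{area}), $T$ is the conditional expectation with respect to $\mu$, given the endpoint $q$. Moreover
\begin{equation}\label{ST}
S_\rho(p)=\int_\g\hat G\big(T(\varphi_0/w),\dots,T(\varphi_s/w)\big)\,d\mu .
\end{equation}

The model situation is the quotient map $\g\to\g/H$, where $H$ is a closed subgroup of the additive group $\g$. Here the conditional expectation is the orthogonal projection of $L^2(w\,d\zeta)$ onto the $H$-periodic functions:
$$T_Hf(\zeta)=\int_H(fw)(\zeta+h)\,dh\Big/\int_Hw(\zeta+h)\,dh .$$
Define $S(H)$ by (\ref{ST}), with $T_H$ and $w\,d\zeta$ in place of $T$ and $\mu$. Equivalently, $S(H)$ is the integral over $\g/H$ of $\hat G$ applied to the periodizations of the $\varphi_k$. This description does not involve $w$, and it shows that $S^\gamma(H)=S(\gamma H)$.

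Consider a sequence of manifolds $M_i$, frames $p_i$ and scales $\rho_i\to0$. We call it \emph{admissible} if $\cE_{\rho_i}(p_i)\to0$. For an admissible sequence, we write $(p_i,\rho_i)\to H$ if $T_if\to T_Hf$ in $L^1(w\,d\zeta)$ for every bounded measurable $f$.

\begin{lemma}\label{group}
Every admissible sequence has a subsequence converging to a closed subgroup $H\subset\g$.
\end{lemma}
\begin{proof1}
Fix a unit vector $\eta$ and put $b=\partial_\eta\log w$, a bounded function. By Lemma \ref{jacobi}, $\partial_\eta q=\rho E_{\eta'}$ with $\eta'=\eta+O(a)$. Hence, for $f\in C_c^\infty(\g)$, (\ref{transl}) and the quotient rule give
$$\partial_\eta Tf=T(\partial_\eta f+fb)-Tf\,Tb+O\Big(a+\frac{u_*}{u[w]}\Big)\quad\textrm{on }\{\chi>0\}.$$
By (\ref{area}), the integral of the error against $\mu$ is $O(\cE_\rho(p))$. The same is true of $\int|\partial_\eta\chi|\,w\,d\zeta$, by Lemma \ref{jacobi}. The function $\chi Tf$ is locally Lipschitz, because $u[w]\circ q\ge\chi w$. Thus $\chi_iT_if$ is bounded in $W^{1,1}_{\rm loc}$.

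The operators $\chi_iT_i$ are uniformly bounded on $L^1(w\,d\zeta)$ and on $L^\infty$, and $\chi_i\to1$ in measure. By Rellich's theorem and a diagonal argument, along a subsequence $T_if$ converges in $L^1(w\,d\zeta)$ for every bounded $f$. Call the limit $T_\infty f$.

The operator $T_\infty$ is positive and symmetric, and it satisfies $T_\infty1=1$ and $T_\infty(f\,T_\infty f')=T_\infty f\,T_\infty f'$. Its range $\mathcal A$ is therefore an algebra closed under bounded almost everywhere convergence. So $\mathcal A$ consists of the bounded functions measurable for some $\sigma$-algebra, and $T_\infty$ is the conditional expectation. In the limit,
\begin{equation}\label{comm}
\partial_\eta T_\infty f=T_\infty\partial_\eta f+T_\infty\big(b\,(f-T_\infty f)\big).
\end{equation}
By approximation this holds for all bounded Lipschitz $f$. In particular $T_\infty$ preserves this class, and the Lipschitz elements of $\mathcal A$ are dense in $\mathcal A$ in $L^1(w\,d\zeta)$.

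We claim that $\mathcal A$ is invariant under translations. Let $f\in\mathcal A$ be Lipschitz, and put $f_s=f(\cdot+s\eta)$ and $z_s=f_s-T_\infty f_s$. Then (\ref{comm}) gives
$$\partial_sz_s-\partial_\eta z_s=T_\infty(b\,z_s),\qquad z_0=0 .$$
Integrating along characteristics, $\|z_s\|_\infty\le\|b\|_\infty\int_0^s\|z_t\|_\infty dt$. So $z_s=0$, which proves the claim.

Let $H$ be the closed group of common periods of the continuous elements of $\mathcal A$. If all these functions agree at $\zeta$ and $\zeta'$, then by the claim $\zeta-\zeta'\in H$. So they separate the points of $\g/H$, and hence generate its Borel $\sigma$-algebra. Therefore $T_\infty=T_H$.
\end{proof1}

By (\ref{ST}), if $(p_i,\rho_i)\to H$ then $S_{\rho_i}(p_i)\to S(H)$ for every observable $S$. Conversely, $\|T_Hf\|^2_{L^2(w)}$ is the value at $H$ of an observable when $f\in C_c^\infty(\g)$. Letting $f$ run through a countable dense set, we obtain countably many observables whose values determine $H$. We denote this family by $Z$ and regard it as taking values in a compact product of intervals. For admissible sequences, $(p_i,\rho_i)\to H$ is then equivalent to $Z_{\rho_i}(p_i)\to Z(H)$. In particular,
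\begin{equation}\label{scale}
(p_i,\rho_i)\to H\quad\textrm{implies}\quad(p_i,\rho_i/\lambda)\to\lambda H\quad\textrm{for every }\lambda>0 .
\end{equation}

We next follow $H$ along a flow line of fixed length. Given $\eta\in\g$, define $\Pi_t(p)\in\mathrm{SL}(\g)$ by
$$\frac d{dt}\Pi_t=L^{R(p\cdot t\eta)}_\eta\,\Pi_t,\qquad\Pi_0=1 .$$

\begin{lemma}\label{parallel}
Fix $\eta$ and $t$, and put $p_i'=p_i\cdot t\eta$. Suppose that $(p_i,\rho_i)$ and $(p_i',\rho_i)$ are admissible, that $\bar\kappa(p_i,t\eta)$ is bounded, that $\overline{\cE_{\rho_i}}(p_i,t\eta)\to0$, and that $\Pi_t(p_i)\to\Pi$. Then $(p_i,\rho_i)\to H$ if and only if $(p_i',\rho_i)\to\Pi H$.
\end{lemma}
\begin{proof1}
The matrices $\gamma_s=\Pi_t\Pi_s^{-1}$ stay in a compact subset of $\mathrm{SL}(\g)$ and satisfy $\dot\gamma_s=-\gamma_sL$, where $L=L_\eta^{R(p_i\cdot s\eta)}$. Differentiate $(S^{\gamma_s})_{\rho_i}(p_i\cdot s\eta)$ in $s$. The term coming from $\dot\gamma_s$ cancels the main term in Lemma \ref{deriv}, leaving $O(\cE_{\rho_i}(p_i\cdot s\eta))$. Hence
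$$S_{\rho_i}(p_i')=(S^{\Pi_t(p_i)})_{\rho_i}(p_i)+o(1)=(S^\Pi)_{\rho_i}(p_i)+o(1).$$
Since $S^\Pi(H)=S(\Pi H)$, the lemma follows.
\end{proof1}

The next lemma replaces the usual commutator argument for short loops.

\begin{lemma}\label{abelian}
Suppose that $(p_i,\rho_i)\to H$ with $H$ discrete, that $\cE'_{\rho_i}(p_i)\to0$, and that $R(p_i)\to R$. Then $L^R_hh'=0$ for all $h,h'\in H$. In particular, $Av'=A'v$ for all $(v,A),(v',A')\in\spn H$.
\end{lemma}
\begin{proof1}
Let $S$ be an observable, and consider the difference quotient
$$\delta_i(\eta)=\rho_i^{-1}\big(S_{\rho_i}(p_i\cdot\rho_i\eta)-S_{\rho_i}(p_i)\big)=\int_0^1(E_\eta S_{\rho_i})(p_i\cdot t\rho_i\eta)\,dt .$$
We evaluate the integrand by Lemma \ref{deriv}. Along the path $t\mapsto p_i\cdot t\rho_i\eta$, the oscillation of $R$ is at most $C\rho_i|\eta|\bar F(p_i,\rho_i\eta)$. By Lemma \ref{deriv} again, the oscillation of any fixed observable is at most $C\rho_i|\eta|(\bar\kappa+\overline{\cE_{\rho_i}})(p_i,\rho_i\eta)$. As functions of $\eta$, both bounds tend to zero in $L^1_{\rm loc}(\g)$, and so does $\overline{\cE_{\rho_i}}(p_i,\rho_i\eta)$. Since $\partial_LS$ is linear in $L$, it follows that $\delta_i$ converges locally in measure to the linear function
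$$\delta(\eta)=(\partial_{L^R_\eta}S)(H)=\frac d{dt}\Big|_{t=0}S\big(\exp(tL^R_\eta)H\big).$$
Now $\delta_i$ depends only on the endpoint $p_i\cdot\rho_i\eta$, so $T_i$ fixes $\tanh\delta_i$ on $\{\chi_i>0\}$. Hence $T_H$ fixes $\tanh\delta$. Thus $\delta$ is $H$-periodic, and $\delta(h)=0$ for $h\in H$.

Fix $h,h'\in H$ and put $H_t=\exp(tL^R_h)H$ and $h'_t=\exp(tL^R_h)h'$. Take $\varphi_0=w$. Let $\varphi_1,\varphi_2$ be supported in small balls about $0$ and $h'$. Let $\varphi_3$ be supported in a small ball about $0$ and equal to $1$ on the support of $\varphi_1$. On that support the periodization of $w$ is bounded, uniformly for small $t$. So we can choose a smooth $G$, vanishing on $\{t_1=0\}$, such that $\hat G=t_1t_2/t_3$ at the points that occur there. For small $t$ this gives
$$S(H_t)=\int_\g\varphi_1(\zeta)\,\varphi_2(\zeta+h'_t)\,d\zeta .$$
The derivative at $t=0$ vanishes for all such $\varphi_1$ and $\varphi_2$, which forces $L^R_hh'=0$. The last assertion is the first component of (\ref{L}).
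\end{proof1}

Finally we need a quantity that detects the first scale of collapse. On $\{\chi>0\}$ let
$$y(\zeta)=\frac{\chi\,w}{u[w]\circ q},$$
and put $y=0$ elsewhere. This is the conditional probability of $\zeta$ given its endpoint, so the values of $y$ on each fiber of $q$ add up to at most $1$. Define
$$\Theta_\rho(p)=\int_\g y\,d\mu .$$
Let $\hat\mu$ be the measure on pairs obtained by choosing $\zeta$ according to $\mu$, and then $\zeta'$ in the same fiber of $q$ with probability $y(\zeta')$. By (\ref{area}) it is symmetric. Both of its marginals equal $\mu$, and $\Theta_\rho(p)=\hat\mu\{\zeta=\zeta'\}$.

\begin{lemma}\label{collision}
There are constants $\tau\in(\frac12,1)$ and $c,K>0$, depending only on $d$, with the following properties.
\begin{enumerate}
\item[(i)] For fixed $M$ and $p$, $\Theta_\rho(p)\to1$ as $\rho\to0$.
\item[(ii)] If $(p_i,\rho_i)\to H$ and $H$ has a nonzero element of norm at most $1$, then $\Theta_{\rho_i}(p_i)<\tau$ for large $i$.
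\item[(iii)] If $(p_i,\rho_i)\to\{0\}$ and $\Theta_{\rho_i/2}(p_i)\ge\tau$ for all $i$, then $\Theta_{\rho_i}(p_i)\to1$.
\item[(iv)] If $\Theta_\rho(p)\ge\tau$ and $p$ lies over $x\in M$, then $\vol\,B(x,K\rho)\ge c\rho^D$.
\end{enumerate}
\end{lemma}
\begin{proof1}
(i) The map $\xi\mapsto p\cdot\xi$ is injective on some ball $|\xi|\le\delta$. Hence $\hat\mu\{\zeta\ne\zeta'\}\le2\mu\{|\zeta|>\delta/\rho\}\to0$, while $\mu(\g)\to1$.

(ii) Let $f(\zeta)=\zeta/\jp\zeta$. Since $|f|<1$,
$$\int|f-Tf|^2d\mu=\frac12\int|f(\zeta)-f(\zeta')|^2d\hat\mu\le2\big(\mu(\g)-\Theta_\rho(p)\big).$$
The group $H$ contains some $h$ with $\frac12\le|h|\le1$. In the limit the left side is $\|f-T_Hf\|^2\ge\|f-T_{\mathbb Zh}f\|^2$. The last quantity is continuous in $h$, and it is positive because $f$ is injective. So it has a positive lower bound on $\frac12\le|h|\le1$, and this determines $\tau$.

(iii) Compute as in Lemma \ref{group}, using $\chi y=\chi^2w/(u[w]\circ q)$. We find that
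$$\partial_\eta(\chi y)=\chi y\,(b-Tb)+\textrm{error},$$
where the error has norm $O(\cE_\rho(p))$ in $L^1(w\,d\zeta)$. Here $T_ib\to b$. So along any subsequence we may assume, by the Poincar\'e inequality, that $y_i$ converges in measure to a constant $y_\infty$.

Put $w'(\zeta)=2^Dw(2\zeta)$ and $f=w'/w$, which is bounded above and away from zero. Changing variables,
$$\Theta_{\rho_i/2}(p_i)=\int y_i\,\frac{f}{T_if}\,f\,d\mu_i\ \longrightarrow\ y_\infty .$$
Thus $y_\infty\ge\tau>\frac12$. Outside a set of $\hat\mu_i$-measure tending to zero, both $y_i(\zeta)$ and $y_i(\zeta')$ then exceed $\frac12$. As $\zeta$ and $\zeta'$ lie in one fiber, they must be equal. Hence $\Theta_{\rho_i}(p_i)\to1$.

(iv) Choose $K$ so that $2\int_{|\zeta|>K}w\le\frac14$. By the area formula,
$$\frac14\le\int_{|\zeta|\le K}y\,d\mu\le(\sup w)\,\rho^{-D}\,\vol_P\,B(p,K\rho)\le C\rho^{-D}\,\vol\,B(x,K\rho).$$
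This completes the proof.
\end{proof1}

\sect{Non-collapsing}

The sign of the Ricci curvature enters only through the following lemma. Let $\mathrm{Gr}$ be the disjoint union of the Grassmannians of subspaces of $\g$. Let $e_1,\dots,e_d$ be the standard basis of $\R^d\subset\g$. For a smooth function $\Psi$ on $\mathrm{Gr}$ and an algebraic curvature tensor $R$, put
$$\cL_k\Psi(W,R)=\frac d{dt}\Big|_{t=0}\Psi\big(\exp(tL^R_{e_k})W\big).$$
By (\ref{L}), $L^R_{e_k}(v,A)=(Ae_k,R(e_k,v))$.

\begin{lemma}\label{bochner}
Let $(W,R)$ be a random pair with $W\in\mathrm{Gr}$, $\Ric(R)\le-\mathrm{Id}$ and $\EE|R|^2<\infty$. Suppose that
\begin{enumerate}
\item[(a)] almost surely, $Av'=A'v$ for all $(v,A),(v',A')\in W$;
\item[(b)] $\EE\,\cL_k\Psi(W,R)=0$ for all $k$ and all smooth $\Psi$.
\end{enumerate}
Then $W=0$ almost surely.
\end{lemma}
\begin{proof1}
Let $V\subset\R^d$ be the projection of $W$. We first show that $W\cap\so=0$ almost surely. Let $\Sigma\subset\mathrm{Gr}$ be the locus on which $\dim W$ and $\dim(W\cap\so)$ take given values. It is a submanifold, being an orbit of the group of linear maps of $\g$ that preserve $\so$.

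Let $z=(z_1,\dots,z_l)$ be local defining functions for $\Sigma$, and let $\psi$ be a test function supported in their domain. Let $\beta$ be a test function on $\R^l$ equal to $1$ near $0$. Apply (b) to $\Psi=\psi z_s\beta(z/\delta)$ and let $\delta\to0$. Dominated convergence gives $\EE[\psi\,1_\Sigma\,\cL_kz_s]=0$. The operator $L^R_{e_k}-L^0_{e_k}$ annihilates $\so$, so it acts tangentially to $\Sigma$. Hence on $\Sigma$ the quantity $\cL_kz_s$ depends only on $W$. As $\psi$ is arbitrary, $L^0_{e_k}$ acts tangentially to $\Sigma$ at almost every $W\in\Sigma$.

For such a $W$, the operator $L^0_{e_k}$ maps $W\cap\so$ into $W+\so$. So if $(0,A)\in W$, then $Ae_k\in V$ for all $k$. But (a) gives $AV=0$, so the range of the skew matrix $A$ is orthogonal to $V$. Therefore $A=0$.

Now work on the component where $\dim W=l\ge1$. For any basis $\xi_\alpha=(v_\alpha,A_\alpha)$ of $W$ put
$$\sigma(W)=\frac{\det\jp{v_\alpha,v_\beta}}{\det\jp{\xi_\alpha,\xi_\beta}}\in[0,1].$$
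We have shown that $\sigma>0$ almost surely. On $\{\sigma>0\}$ define
$$Y_k(W)=\sum_{\alpha,\beta}G^{\alpha\beta}\jp{A_\alpha e_k,v_\beta},\qquad(G^{\alpha\beta})=(\jp{v_\alpha,v_\beta})^{-1}.$$
This does not depend on the basis. Differentiating the two determinants gives $\cL_k\log\sigma=2(Y_k-N_k)$, where $|N_k|\le C(1+|R|)$.

Choose the basis so that the $v_\alpha$ are orthonormal. Differentiating $Y_k$ and summing over $k$, we obtain
$$\sum_k\cL_kY_k=-\sum_\alpha\Ric(v_\alpha,v_\alpha)+\sum_\alpha|A_\alpha|^2-\sum_{\alpha,\beta}\Big(|A_\alpha v_\beta|^2+\jp{A_\alpha v_\beta,A_\beta v_\alpha}\Big).$$
By (a), the last sum equals $2\sum|A_\alpha v_\beta|^2$. Also $\jp{A_\alpha v_\beta,v_\gamma}$ is symmetric in $\alpha,\beta$ and skew in $\beta,\gamma$, so it vanishes. Thus $A_\alpha$ maps $V$ into $V^\perp$, and skew-symmetry gives $|A_\alpha|^2\ge2\sum_\beta|A_\alpha v_\beta|^2$. Consequently
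$$\sum_k\cL_kY_k\ge l .$$

For $s>0$, let $\beta_s$ be a smooth function equal to $0$ on $(-\infty,-s-1]$ and to $1$ on $[-s,\infty)$, with $0\le\beta_s'\le2$. Then $\beta_s(\log\sigma)Y_k$ is smooth on the Grassmannian, and
$$\sum_k\cL_k\big(\beta_s(\log\sigma)Y_k\big)\ge l\beta_s+2\beta_s'\big(|Y|^2-|Y||N|\big)\ge l\beta_s-\tfrac12\beta_s'|N|^2 .$$
The left side has mean zero by (b). As $s\to\infty$, the mean of $\beta_s'|N|^2$ tends to zero by dominated convergence, and the mean of $\beta_s$ tends to the probability that $\dim W=l$. So this probability is zero.
\end{proof1}

\noindent
{\bf Proof of Theorem 3} \ Let $M_i$ be any sequence satisfying (\ref{hyp}), and let $r_i\to0$. Choose $p$ uniformly at random in the frame bundle $P_i$. We will prove that
\begin{equation}\label{goal}
\mathrm{Prob}\big(\Theta_{r_i}(p)<\tau\big)\to0 .
\end{equation}
This implies the theorem. Indeed, if it failed for some $\ep$, we could choose $M_i$ violating it with $v=1/i$. Taking $r_i$ with $cr_i^D=1/i$, we would have a contradiction between (\ref{goal}) and Lemma \ref{collision}(iv). In proving (\ref{goal}) we may pass to subsequences freely.

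\medskip\noindent\emph{Step 1: the first scale of collapse.}
Let $\mathcal R_i=\{r_i,r_i/2,r_i/4,\dots\}$ and $e_i^*=\sum_{\rho\in\mathcal R_i}(\cE_\rho+\cE'_\rho)$. By (\ref{mean}) and (\ref{hyp}),
$$\EE\,e_i^*\le C(1+\Lambda)\,r_i\to0 .$$
Call $p$ \emph{thin} if $\Theta_\rho(p)<\tau$ for some $\rho\in\mathcal R_i$. In that case let $\ell(p)$ be the smallest such $\rho$, which exists by Lemma \ref{collision}(i). Otherwise put $\ell(p)=r_i$. In both cases $\Theta_{\ell(p)/2}(p)\ge\tau$.

Suppose that $e_i^*(p_i)\to0$ and $(p_i,\ell(p_i))\to H$. By (\ref{scale}) and Lemma \ref{collision}(ii), $2H$ has no nonzero element of norm at most $1$. By Lemma \ref{collision}(iii), $H\ne0$ if the $p_i$ are thin. Thus
\begin{equation}\label{discrete}
H\textrm{ is discrete, and it is nonzero if the }p_i\textrm{ are thin.}
\end{equation}

\medskip\noindent\emph{Step 2: a random limit.}
We will use the following consequence of the portmanteau theorem. Suppose that random variables $U_i(p)$ converge in law in a Polish space, and that $\delta_i(p)\to0$ in probability. Then every point in the support of the limit law is, along a subsequence, a limit of values $U_i(p_i)$ with $\delta_i(p_i)\to0$. So a property shared by all such limits holds almost surely.

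Put $Z_i(p)=Z_{\ell(p)}(p)$. We may assume that the triple formed by $Z_i(p)$, $R(p)$ and the indicator of thinness converges in law. By Lemma \ref{group} and (\ref{discrete}), the limit has the form $(Z(H),R,\iota)$, where $H$ is a discrete group and $H\ne0$ whenever $\iota=1$. We have $\Ric(R)\le-\mathrm{Id}$ and $\EE|R|^2\le\Lambda$. By Lemma \ref{abelian}, $W=\spn H$ satisfies condition (a) of Lemma \ref{bochner}.

The map $Z(H)\mapsto\spn H$ on discrete groups is Borel. Indeed its graph is $\sigma$-compact, being a continuous image of the space of linearly independent tuples in $\g$. Approximate this map in probability by simple functions whose sets of discontinuity are null for the limit law. A diagonal argument then gives measurable maps $W_i:P_i\to\mathrm{Gr}$ such that $(Z_i,W_i,R)$ converges in law to $(Z(H),W,R)$.

\medskip\noindent\emph{Step 3: invariance.}
Fix $k$ and $t\in[0,1]$, and put $p'=p\cdot te_k$. This point is also uniformly distributed. With $\Pi_t$ defined by $\eta=e_k$, we claim that
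\begin{equation}\label{inv}
\mathrm{dist}\big(W_i(p'),\Pi_t(p)W_i(p)\big)\to0\quad\textrm{in probability},
\end{equation}
for any metric inducing the topology of $\mathrm{Gr}$.

The variables $\bar\kappa(p,te_k)$ are tight, and hence so are the $\Pi_t(p)\in\mathrm{SL}(\g)$. Also $e_i^*(p)+e_i^*(p')+\overline{e_i^*}(p,te_k)\to0$ in probability. Consider any joint limit in law of $(Z_i,W_i)(p)$, $(Z_i,W_i)(p')$, $\Pi_t(p)$ and $\bar\kappa(p,te_k)$. By Step 2 it suffices to treat sequences $p_i$, $p_i'$ along which these errors tend to zero, $\bar\kappa(p_i,te_k)$ is bounded, and
$$(p_i,\ell_i)\to H,\qquad(p_i',\ell_i')\to H',\qquad\Pi_t(p_i)\to\Pi,$$
where $\ell_i=\ell(p_i)$ and $\ell_i'=\ell(p_i')$. We must show that $\spn H'=\Pi\,\spn H$.

Reversing the flow if necessary, assume that $\ell_i'\le\ell_i$. Lemma \ref{parallel} gives $(p_i,\ell_i')\to\Pi^{-1}H'$. If $\ell_i'=\ell_i$ infinitely often, we are done. Otherwise $\ell_i'<r_i$, so $p_i'$ is thin and $H'\ne0$. Choose a power of two $\lambda\ge1$ such that $\lambda^{-1}\Pi^{-1}H'$ has a nonzero element of norm at most $1$. By (\ref{scale}) and Lemma \ref{collision}(ii), $\Theta_{\lambda\ell_i'}(p_i)<\tau$ for large $i$. Whether or not $\lambda\ell_i'\le r_i$, it follows that $\ell_i\le\lambda\ell_i'$. So $\ell_i/\ell_i'$ is constant along a subsequence, and by (\ref{scale}) $H'$ is a scalar multiple of $\Pi H$. This proves (\ref{inv}).

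\medskip\noindent\emph{Step 4: conclusion.}
For smooth $\Psi$ we have
$$\Psi\big(\Pi_1(p)W_i(p)\big)-\Psi\big(W_i(p)\big)=\int_0^1\cL_k\Psi\big(\Pi_t(p)W_i(p),R(p\cdot te_k)\big)\,dt .$$
By (\ref{inv}) and the invariance of volume, the mean of the left side tends to zero. The function $\cL_k\Psi$ is affine in $R$ with coefficients that are smooth in $W$, and $R$ is bounded in $L^2$. So by (\ref{inv}) and the Cauchy-Schwarz inequality, replacing $\Pi_t(p)W_i(p)$ by $W_i(p\cdot te_k)$ changes the mean of the right side by $o(1)$. Using the invariance of volume once more, we get $\EE\,\cL_k\Psi(W_i(p),R(p))\to0$.

The $L^2$ bound makes these variables uniformly integrable, so condition (b) of Lemma \ref{bochner} holds in the limit. That lemma gives $H=0$ almost surely, and hence $\iota=0$ almost surely. The probability that $p$ is thin therefore tends to zero, and (\ref{goal}) follows. \hfill$\square$

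\sect{Einstein metrics and Bergman kernels}

We first check the integral bounds (\ref{hyp}). Both lemmas below are essentially known; compare \cite{BKN} for the first and \cite{DuS} for the second.

\begin{lemma}\label{gradient}
On a closed Einstein $d$-manifold, $\int|\nabla\Rm|\le C(d)\int(1+|\Rm|^2)$.
\end{lemma}
\begin{proof1}
The tensor $\nabla\Rm$ satisfies the second Bianchi identity, and its divergence vanishes. No nonzero tensor $e\otimes Q$ satisfies both linear conditions, since $e\wedge Q=0$ and $\iota_eQ=0$ imply $Q=0$. By compactness there is $c=c(d)>0$ with $|\nabla_e\Rm|^2\le(1-c)|\nabla\Rm|^2$ for all unit vectors $e$. Hence $|\nabla\kappa|^2\le(1-c)|\nabla\Rm|^2$.

For an Einstein metric $|\Delta\Rm|\le C|\Rm|^2$, and so $\kappa\Delta\kappa+|\nabla\kappa|^2\ge|\nabla\Rm|^2-C\kappa^3$. Dividing by $\kappa$ and integrating gives $\int|\nabla\Rm|^2/\kappa\le C\int\kappa^2$. Now use $|\nabla\Rm|\le|\nabla\Rm|^2/\kappa+\kappa$.
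\end{proof1}

\begin{lemma}\label{chern}
Let $X$ be a compact complex $n$-fold with $K_X$ ample. Then all Chern numbers of $X$ are bounded in absolute value by $C(n)K_X^n$. Consequently the K\"ahler-Einstein metric satisfies $\int|\Rm|^2\le\Lambda(n)\,\vol(X)$, and for $m\ge2$,
$$\dim H^0(X,K_X^m)\le\Big(1+\frac{C(n)}m\Big)\frac{m^nK_X^n}{n!} .$$
\end{lemma}
\begin{proof1}
By Demailly \cite{De}, $K_X^{m}$ is very ample for all $m\ge m_1(n)$. The bundle $J$ of $1$-jets of $K_X^{m_1}$ is then globally generated, and there is an exact sequence
$$0\to\Omega^1_X\otimes K_X^{m_1}\to J\to K_X^{m_1}\to0 .$$
By \cite{DPS}, any monomial $c_I(J)$ of degree $l$ in the Chern classes of a nef bundle satisfies $0\le c_I(J)\cdot K_X^{n-l}\le c_1(J)^l\cdot K_X^{n-l}$. Here $c_1(J)=(1+(n+1)m_1)K_X$. The Chern classes of $X$ are polynomials in $K_X$ and the Chern classes of $J$, with coefficients depending only on $n$. This proves the first claim.

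By the Chern-Weil formula, $\int|\Rm|^2\omega^n$ is a universal linear combination of $K_X^n$ and $c_2(X)\cdot K_X^{n-2}$, the latter being absent when $n=1$. The last claim follows from Riemann-Roch and Kodaira vanishing.
\end{proof1}

\noindent
{\bf Proof of Theorem 2} \ By Lemma \ref{chern} it is enough to prove the Riemannian statement. By Lemma \ref{gradient} and Theorem 3, there is $v=v(d,\Lambda,\ep)$ such that the complement of $\Omega=\{x:\vol\,B(x,1)\ge v\}$ has volume at most $\frac\ep2\vol(M)$.

We now use a theorem of Cheeger and Naber \cite{CN}: on an Einstein manifold with $|\Ric|\le d-1$ and $\vol\,B(x,1)\ge v$, the points $z\in B(x,1)$ with $\sup_{B(z,s)}|\Rm|>s^{-2}$ have total volume at most $C(d,v)\,s$, for $0<s<1$.

Take a maximal $1$-separated subset of $\Omega$. The unit balls about its points cover $\Omega$, and by the Bishop-Gromov inequality there are at most $C(d)\vol(M)/v$ of them. So for small $s=s(d,v,\ep)$ we have $|\Rm|\le s^{-2}$ on $B(z,s)$ for all $z\in\Omega$ outside a set of volume $\frac\ep2\vol(M)$. At such a point $\vol\,B(z,s)\ge c(d)vs^d$. By Cheeger, Gromov and Taylor \cite{CGT}, the injectivity radius at $z$ is then at least $c(d,v)s$. \hfill$\square$

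\bigskip
It remains to construct peak sections at the points of bounded geometry. We use Tian's method \cite{Ti} in the rescaled form of \cite{DS}.

\begin{lemma}\label{peak}
Given $n$, $r$ and $\ep>0$, there is $m_2=m_2(n,r,\ep)$ such that
$$|m^{-n}B_m(x)-1|+|\omega_m-\omega|_\omega(x)\le\ep\qquad\textrm{whenever }r(x)\ge r\textrm{ and }m\ge m_2 .$$
\end{lemma}
\begin{proof1}
Consider any sequence $(X_i,x_i,m_i)$ with $r(x_i)\ge r$ and $m_i\to\infty$. By elliptic regularity for the Einstein equation, a subsequence of $(X_i,m_i\omega_i,x_i)$ converges smoothly to flat $\mathbb C^n$. The bundle $K_{X_i}^{m_i}$ has curvature form $m_i\omega_i$. In a radial gauge it therefore converges smoothly to the trivial bundle with metric $e^{-|z|^2}$. We take all norms with respect to the rescaled metrics. Let $\mathcal F$ be the space of square integrable holomorphic sections of the limit bundle.

Given $\sigma\in\mathcal F$, cut it off on slowly growing balls and transplant it to $X_i$. The $\overline\partial$ of the result tends to zero in $L^2$ and in $C^\infty_{\rm loc}$. We have $m_i\omega_i+\Ric(\omega_i)\ge\frac12m_i\omega_i$ on all of $X_i$, so H\"ormander's estimate \cite{H} holds with a uniform constant. It gives global holomorphic sections $\sigma_i$ that differ from the transplanted ones by $o(1)$ in $L^2(X_i)$. Thus $\sigma_i\to\sigma$ locally smoothly, and no $L^2$ mass escapes to infinity.

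By interior estimates, the Bergman kernels $\mathcal K_i(z,z')$ are locally bounded with all derivatives, and the sections $\mathcal K_i(\cdot,z')$ are bounded in $L^2$. Any limit $\mathcal K(\cdot,z')$ lies in $\mathcal F$. Passing to the limit in $\jp{\sigma_i,\mathcal K_i(\cdot,z')}=\sigma_i(z')$ shows that $\mathcal K$ is the reproducing kernel of $\mathcal F$, whose density is identically $1$. So $m_i^{-n}B_{m_i}\to1$ in $C^2_{\rm loc}$ for the rescaled metrics. Finally,
$$|\omega_m-\omega|_\omega=\frac1{2\pi}\big|\partial\overline\partial\log B_m\big|_{m\omega},$$
and the right side tends to zero at $x_i$.
\end{proof1}

\noindent
{\bf Proof of Theorem 1} \ Fix $0<\delta<1$ and write $V=\int_X\omega^n$. By Theorem 2 there is $r=r(n,\delta)$ such that $\Omega=\{r(x)\ge r\}$ satisfies $\int_\Omega\omega^n\ge(1-\delta)V$. Let $m\ge\max\{m_1(n),m_2(n,r,\delta),1/\delta\}$. On $\Omega$ the integrand in Theorem 1 is at most $\delta$.

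The functions $\mathrm{tr}_\omega\omega_m$ and $m^{-n}B_m$ are non-negative. Since $\omega_m$ is cohomologous to $\omega$, and by Lemma \ref{chern},
$$\int_X(\mathrm{tr}_\omega\omega_m)\,\omega^n=nV,\qquad\int_Xm^{-n}B_m\,\omega^n\le(1+C\delta)V .$$
By Lemma \ref{peak}, the corresponding integrals over $\Omega$ are at least $(n-C\delta)V$ and $(1-C\delta)V$. So both integrals over $X\setminus\Omega$ are at most $C\delta V$. As $|\omega_m|_\omega\le C\,\mathrm{tr}_\omega\omega_m$, the integral in Theorem 1 is at most $C(n)\delta V$. Choosing $\delta=\ep/C(n)$ finishes the proof. \hfill$\square$

\end{document}
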